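\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CS}{\mathcal{CS}}
\newcommand{\supp}{\operatorname{supp}}

\title{Robust stability and density of stable hypersurfaces in symplectic four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a closed hypersurface in a symplectic four-manifold remains stable under all small smooth perturbations if and only if it is of contact type or has a global cross-section. Every other hypersurface is a $C^\infty$-limit of unstable ones, and for every $\alpha<1$ it is a $C^{1,\alpha}$-limit of stable hypersurfaces near which instability is generic. In the opposite direction, every hypersurface is a $C^{1,\alpha}$-limit of non-degenerate stable hypersurfaces. This range of exponents is optimal: in no symplectic four-manifold are stable hypersurfaces $C^2$-dense. The proofs combine asymptotic cycles with a method for closing many orbit segments at once by a perturbation of bounded curvature.
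\end{abstract}

\tableofcontents

\section{Introduction}

Let $M$ be a hypersurface in a symplectic four-manifold $(W,\Omega)$. Throughout, hypersurfaces are smooth, embedded, closed, connected and orientable. The kernel of $\omega=\Omega|_M$ is spanned by a non-vanishing vector field $X$, whose orbits form the characteristic foliation. The hypersurface is \emph{stable}, in the sense of Hofer and Zehnder \cite{HZ}, if some one-form $\lambda$ satisfies $\lambda(X)>0$ and $\iota_Xd\lambda=0$. Stable hypersurfaces are the usual boundary conditions for holomorphic curves, and their three-dimensional theory was developed by Cieliebak and Volkov \cite{CV}. This paper studies the interior and the closure of the set of stable hypersurfaces in the space of all hypersurfaces.

\subsection{Where stability is open.}
Two kinds of hypersurfaces are stable for a reason that survives $C^1$-perturbations: those of contact type, and those whose characteristic foliation has a global cross-section. We denote the union of these two classes by $\CS(W)$.

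Cieliebak, Frauenfelder and Paternain \cite{CFP} showed with a six-dimensional example that stability is not open in general. In dimension four, Cardona \cite[Theorem 1]{C} proved that every stable hypersurface is stable isotopic to a $C^0$-close one near which instability is $C^\infty$-generic. He observed that $C^0$ cannot be replaced by $C^1$ for elements of $\CS(W)$, and suggested that these might be the only hypersurfaces at which stability is open. Our first result confirms this, and shows that they are also the only obstruction to a finer approximation.

\begin{theorem}\label{thm:main}
Let $M$ be a hypersurface in a symplectic four-manifold $(W,\Omega)$ and let $0<\alpha<1$. The following are equivalent.
\begin{itemize}
\item[(a)] $M$ is not of contact type and has no global cross-section.
\item[(b)] $M$ is a $C^\infty$-limit of unstable hypersurfaces.
\item[(c)] Arbitrarily $C^{1,\alpha}$-close to $M$ there is a stable hypersurface $\tilde M$ having a $C^1$-neighborhood in which the unstable hypersurfaces are residual for the $C^\infty$-topology.
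\end{itemize}
If $M$ is stable, then $\tilde M$ in (c) can be chosen stable isotopic to $M$.
\end{theorem}

In particular, the interior of the set of stable hypersurfaces is exactly $\CS(W)$, in every topology from $C^1$ to $C^\infty$.

\subsection{Density of stable hypersurfaces.}
Cardona and Gironella \cite{CG} proved that in dimension at least eight, stable hypersurfaces are not $C^3$-dense in any isotopy class. In dimension four they found open sets of unstable hypersurfaces in certain non-closed symplectic manifolds, leaving open the cases of $\R^4$ and of closed manifolds. We show that in dimension four the answer changes exactly at class $C^2$, whatever the ambient manifold. A hypersurface is \emph{non-degenerate} if no closed characteristic has a root of unity as a Floquet multiplier.

\begin{theorem}\label{thm:dense}
Let $M$ be any hypersurface in a symplectic four-manifold and let $0<\alpha<1$. Arbitrarily $C^{1,\alpha}$-close to $M$ there is a non-degenerate stable hypersurface. It can be chosen to have a $C^2$-neighborhood in which the stable hypersurfaces are $C^\infty$-dense.
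\end{theorem}

\begin{theorem}\label{thm:sharp}
Every symplectic four-manifold contains a hypersurface with a $C^2$-neighborhood consisting of unstable hypersurfaces.
\end{theorem}

It is noted in \cite{C} that it was unknown whether stable hypersurfaces can be approximated by non-degenerate stable ones. It is also noted there that nothing was known on the three-sphere, in any topology, about the density of stabilizable flows among volume-preserving ones. Theorem \ref{thm:dense} settles both questions in H\"older topologies. It also shows that ``residual'' in Theorem \ref{thm:main} cannot in general be strengthened to ``open and dense'', in contrast with the example of \cite{CFP}.

\begin{corollary}\label{cor:intro}
Let $0<\alpha<1$.
\begin{itemize}
\item[(i)] Arbitrarily $C^{1,\alpha}$-close to any hypersurface outside $\CS(W)$ there is a non-empty $C^\infty$-open set in which the stable hypersurfaces are both dense and meager.
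\item[(ii)] On a closed three-manifold with a volume form $\mu$, every non-vanishing $\mu$-preserving field $X$ is a $C^\alpha$-limit of $\mu$-preserving fields $Y$ such that $\iota_Y\mu$ is stabilizable and cohomologous to $\iota_X\mu$.
\end{itemize}
\end{corollary}

Cardona, Edtmair and Prasad \cite{CEP} recently proved that a stable hypersurface on which $[\omega]$ is a multiple of a rational class is a $C^\infty$-limit of hypersurfaces near which closed characteristics generically equidistribute. By Theorem \ref{thm:dense}, hypersurfaces with the latter property are $C^{1,\alpha}$-dense in $\R^4$.

Two questions are not settled here. We do not know whether the approximation in Theorem \ref{thm:main}(c) can be made $C^\infty$-small. We also do not know whether stable hypersurfaces are $C^2$-dense in isotopy classes that contain no Anosov hypersurface, such as those of spheres.

\subsection{Outline of the proofs.}
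By the duality of Schwartzman and Sullivan \cite{Sc,Su}, the fact that $M\notin\CS(W)$ is witnessed by an invariant measure with finitely many ergodic components. Perturbations that fix its support stay outside $\CS(W)$. We show that a generic such perturbation has no first integral, and is therefore unstable. This is a relative version of the non-integrability theorem of \cite[Section 5]{C}, and our proof does not need KAM theory.

For density, we divide a transversal to the flow into cells of side $\rho$. As in Lax's approximation of measure-preserving maps by permutations \cite{La}, the marriage theorem gives a permutation of the cells that follows the return map. We realize it by periodic tubes, using a perturbation whose $C^2$-norm is bounded independently of $\rho$. In each tube we place two thinner tubes of opposite signs, and we shift the positive ones along about $1/\rho$ concentric squares. Every orbit then links the resulting signed collection of tubes at a rate of order $1/\rho$, up to a bounded error, and this produces a stabilizing form. Related uses of positive linking and of signed bindings appear in \cite{CDHR} and \cite{CV2}.

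The same closing procedure turns the witnessing measure into finitely many persistent closed orbits, which gives Theorem \ref{thm:main}(c). Theorem \ref{thm:sharp} comes from a magnetic flow on a non-orientable Lagrangian surface.

\paragraph{Organization of this paper.} Section \ref{s:pre} collects criteria for stability. Section \ref{s:unst} proves the equivalence of (a) and (b) in Theorem \ref{thm:main}. Section \ref{s:close} contains the closing procedure, which is used in Section \ref{s:dense} to prove Theorem \ref{thm:dense} and in Section \ref{s:gen} to complete the proof of Theorem \ref{thm:main}. Theorem \ref{thm:sharp} is proved in Section \ref{s:sharp}.

\section{Preliminaries}\label{s:pre}

We first set up perturbations of hypersurfaces, and then express stability in terms of invariant measures.

\subsection{Graphs and stabilizing forms}\label{ss:graphs}
Fix a one-form $\lambda_0$ with $\lambda_0(X)=1$. A neighborhood of $M$ is symplectomorphic to $M\times(-\varepsilon,\varepsilon)$ with the form $\omega+d(s\lambda_0)$. The hypersurfaces near $M$ are the graphs $M_H$ of small functions $H\in C^\infty(M)$, and their topologies are those of $H$. The two-form induced on $M_H\cong M$ is
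$$\omega_H=\omega+d(H\lambda_0).$$
We write $X_H$ for the section of its kernel with $\lambda_0(X_H)=1$. If $H$ is $C^k$-small, then $X_H-X$ is $C^{k-1}$-small.

We are free to change $\lambda_0$ and rescale $X$. Hence, if $\kappa$ is a one-form with $\kappa(X)>0$ on the support of a $C^k$-small function $G$, then $\omega+d(G\kappa)$ is induced on a $C^k$-close hypersurface that agrees with $M$ away from $\supp G$.

A one-form $\lambda$ is \emph{stabilizing} if $\lambda(X)>0$ and $\iota_Xd\lambda=0$. Then $d\lambda=f\omega$, and $f$ is a first integral of $X$. An isotopy of hypersurfaces is \emph{stable} if it carries a smooth family of stabilizing forms. If $f$ is locally constant near $\supp H$, then
\begin{equation}\label{eq:loc}
d(\lambda+fH\lambda_0)=f\omega_H,
\end{equation}
so $\lambda+fH\lambda_0$ stabilizes $M_H$ when $H$ is $C^1$-small.

A hypersurface is of contact type exactly when $f$ can be chosen to be a non-zero constant. It has a global cross-section exactly when $f$ can be chosen to be zero \cite{Sc}. We draw two conclusions:
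\begin{itemize}
\item[-] by \eqref{eq:loc}, $\CS(W)$ is a $C^1$-open set of stable hypersurfaces;
\item[-] a hypersurface outside $\CS(W)$ whose smooth first integrals are all constant is unstable.
\end{itemize}

\subsection{Invariant measures}
The following two lemmas are standard consequences of the ideas in \cite{Sc,Su}.

\begin{lemma}\label{lem:avg}
Suppose that $\iota_Xd\lambda=0$ and that $\int\lambda(X)\,dm>0$ for every invariant probability measure $m$. Then there is a stabilizing form with the same differential as $\lambda$. The hypothesis on measures holds if, for some $T$, the integral of $\lambda$ over every orbit segment of duration $T$ is positive.
\end{lemma}
\begin{proof}
Let $\phi_t$ be the flow of $X$. The form $\lambda_T=\frac1T\int_0^T\phi_t^*\lambda\,dt$ has differential $d\lambda$, and $\lambda_T(X)$ is a time average of $\lambda(X)$. If $\lambda_T(X)$ failed to be positive for arbitrarily large $T$, a weak limit of measures on orbit segments would contradict the hypothesis. The last assertion follows from $\int\lambda(X)\,dm=\int\lambda_T(X)\,dm$.
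\end{proof}

Let $\mathcal E$ be the space of one-forms whose differential is a constant multiple of $\omega$, and let $E$ be its quotient by the exact forms. Then $\dim E\le b_1(M)+1$.

\begin{lemma}\label{lem:meas}
If $M\notin\CS(W)$, there is a finite convex combination $m$ of ergodic probability measures such that $\int\lambda(X)\,dm=0$ for all $\lambda\in\mathcal E$.
\end{lemma}
\begin{proof}
The invariant probability measures map onto a compact convex subset of $E^*$. This set contains $0$. Otherwise a separating functional and Lemma \ref{lem:avg} would give a stabilizing form in $\mathcal E$. So $0$ is a finite convex combination of extreme points. The preimage of an extreme point is a compact face of the set of invariant probability measures, and therefore contains an ergodic measure.
\end{proof}

The support $K$ of this measure is a finite union of orbit closures, so every continuous first integral takes finitely many values on $K$. The next lemma is a special case of \cite[Proposition 3.23]{CV}.

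\begin{lemma}\label{lem:flat}
If $M$ is stable and $K$ is a finite union of orbit closures, there is a stabilizing form $\tilde\lambda$ such that $d\tilde\lambda/\omega$ is locally constant near $K$.
\end{lemma}
\begin{proof}
Let $\lambda$ be stabilizing, with $d\lambda=f\omega$. The smooth functions $\sigma$ that are locally constant near the finite set $f(K)$ form a dense subspace of $C^0(f(M))$. The condition $[\sigma(f)\omega]=0$ defines a closed subspace of finite codimension, which contains the identity. Hence some such $\sigma$, uniformly close to the identity, makes $(\sigma(f)-f)\omega$ exact. This $C^0$-small exact form has a $C^0$-small smooth primitive, given by the Green operator. Add this primitive to $\lambda$.
\end{proof}

\section{Unstable perturbations}\label{s:unst}

In this section we destroy all first integrals while keeping a given invariant set untouched. Let $K$ be a finite, possibly empty, union of orbit closures. Let $\mathcal F_K$ be the set of functions $H$ with $|H|<\varepsilon$ such that $H$ and $dH$ vanish at every point of $K$. With the $C^\infty$-topology it is an open subset of a Fr\'echet space. For $H\in\mathcal F_K$ we have $X_H=X$ on $K$.

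\begin{prop}\label{prop:nonint}
For $H$ in a residual subset of $\mathcal F_K$, every smooth first integral of $X_H$ is constant.
\end{prop}
\begin{proof}
Let $U$ range over a countable basis of non-empty open subsets of $M$. Let $\mathcal I_U$ be the set of $H\in\mathcal F_K$ such that $X_H$ has a first integral with no critical point in $U$. It suffices to prove that each $\mathcal I_U$ is nowhere dense.

Every first integral is critical along a closed orbit that does not have $1$ as a multiplier. The existence of such an orbit through $U$ is an open condition. So it is enough to create one by an arbitrarily small perturbation, in $\mathcal F_K$, of a given $H\in\mathcal I_U$.

Let $f$ be the first integral. The set $f(U)$ is open and $f(K)$ is finite, so by Sard's theorem there is a regular value in $f(U)\setminus f(K)$. A component $S$ of that level meeting $U$ is an orientable surface tangent to $X_H$, hence a torus. It has a neighborhood $T^2\times(-\delta,\delta)$, disjoint from $K$, in which $S=\{r=0\}$ and the tori $\{r=\text{const}\}$ are invariant. There
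$$\omega_H=dr\wedge\sigma_r,$$
where the $\sigma_r$ are closed nowhere-zero one-forms on $T^2$.

The foliation $\ker\sigma_0$ is linear in suitable coordinates \cite{St}. Hence there is a closed one-form $\kappa$ on $T^2$ with $\kappa(X_H)>0$ near $S$. The classes of $\sigma_0$ and $\kappa$ are independent, so $[\sigma_0+\epsilon\kappa]$ is a multiple of a rational class for arbitrarily small $\epsilon$. Add $d(\epsilon\chi(r)\kappa)$ to $\omega_H$, where $\chi$ has small support and $\chi(r)=r$ near $0$. All orbits on $S$ become closed.

Choose one of them that meets $U$. In a small flow box around one of its points, a Hamiltonian that is quadratic near the orbit multiplies the linearized return map by any prescribed element of $SL(2,\R)$ close to the identity. We can thus make the trace different from $2$. By Section \ref{ss:graphs}, both perturbations are realized by $C^\infty$-small changes of the hypersurface away from $K$.
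\end{proof}

\begin{proof}[Proof that (a) and (b) are equivalent in Theorem \ref{thm:main}]
Since $\CS(W)$ is an open set of stable hypersurfaces, (b) implies (a).

Assume (a). Take $m$ from Lemma \ref{lem:meas}, and let $K=\supp m$ and $H\in\mathcal F_K$. If $d\lambda=c\,\omega_H$ with $c$ constant, then $\lambda-cH\lambda_0\in\mathcal E$. Therefore
$$\int\lambda(X_H)\,dm=\int(\lambda-cH\lambda_0)(X)\,dm=0,$$
and $\lambda$ is not stabilizing. So $M_H\notin\CS(W)$ for all $H\in\mathcal F_K$. By Proposition \ref{prop:nonint} and Baire's theorem, $M_H$ is unstable for a dense set of $H\in\mathcal F_K$.
\end{proof}

\section{Closing orbits with bounded curvature}\label{s:close}

We now develop the perturbation used in the rest of the paper. It depends on a small scale $\rho$. Constants, including those implicit in $O(\cdot)$, are independent of $\rho$.

\subsection{Flow boxes and cells}\label{ss:boxes}
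Cover $M$ by finitely many flow boxes. Successively replace a transversal disc of each by finitely many small squares, placed at distinct heights so as to miss the earlier ones, and thicken these squares along the flow. After rescaling $X$ and choosing $\lambda_0$ suitably, we obtain the following data.
\begin{itemize}
\item[-] A finite disjoint union $\Sigma$ of closed squares, each centered at the origin of its own copy of $\R^2$.
\item[-] An embedding in $M$ of a neighborhood of $\Sigma\times[0,4]$, with coordinates $(z,t)=(x,y,t)$, in which $\omega=\omega_0:=dx\wedge dy$, $X=\partial_t$ and $\lambda_0=dt$.
\item[-] Unions of concentric closed squares $\Sigma_0\subset\Sigma_1\subset\Sigma_2\subset\Sigma_3\subset\Sigma$, each in the interior of the next.
\item[-] A time $T$ such that every orbit segment of duration $T$ contains $\{z\}\times[0,4]$ for some $z\in\Sigma_0$.
\end{itemize}
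We call $z\in\Sigma$ a \emph{passage} of an orbit that contains $\{z\}\times[0,4]$. If $H$ is supported in the interior of $\Sigma\times[0,4]$, then $X_H=\partial_t+v$ there, where $\iota_v\omega_0=d_zH$. In other words, the perturbation inserts the Hamiltonian isotopy generated by $H$.

\begin{defi}
A family of such functions $H=H_\rho$ is \textbf{$\rho$-bounded} if $H(z,t)=\rho^2G(z/\rho,t)$, where $G=G_\rho$ and each of its derivatives are bounded independently of $\rho$.
\end{defi}

In this case $\|H\|_{C^j}=O(\rho^{2-j})$ for $j=0,1,2$. Consequently
\begin{equation}\label{eq:holder}
\|H\|_{C^{1,\alpha}}=O(\rho^{1-\alpha}),\qquad \|X_H-X\|_{C^0}=O(\rho).
\end{equation}

A \emph{cell} is a closed square of side $\rho$ centered at a point of $\rho\Z^2$. Let $A$ be the union of the cells contained in $\Sigma_3$. For small $\rho$ it contains a fixed neighborhood of $\Sigma_2$. Let $P:A\to A$ send each point to the next passage of its orbit that lies in $A$. This is an area-preserving bijection, discontinuous in general, with return time $O(1)$.

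\subsection{Moving small discs}
The point of the following lemma is that its constants do not depend on the number of discs.

\begin{lemma}\label{lem:move}
Let $Z\subset\R^2$ be a finite set whose points are at mutual distance at least $\delta$. Let $a_1,b_1,\dots,a_l,b_l$ be distinct points of $Z$ with $|a_j-b_j|\le R$. Let $\psi_j$ be an embedding of the unit disc about $a_j$ that preserves $\omega_0$ and satisfies $\psi_j(a_j)=b_j$. Then there are $c>0$ and a Hamiltonian $G$ on $\R^2\times[0,1]$, zero near $t=0,1$, such that:
\begin{itemize}
\item[-] the time-one map of $G$ equals $\psi_j$ on the $c$-disc about $a_j$;
\item[-] $G$ is supported within distance $R+\delta$ of the points $a_j$, and vanishes on the $c$-discs about the points of $Z\setminus\{a_1,b_1,\dots,a_l,b_l\}$.
\end{itemize}
The constant $c$ and the bounds on $G$ and its derivatives depend only on $\delta$, $R$ and bounds on the derivatives of the $\psi_j$.
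\end{lemma}
\begin{proof}
Color the indices so that points $a_j$ of the same color are more than $2(R+\delta)$ apart. The number of colors needed depends only on $R/\delta$. We treat the colors in successive time intervals. It then suffices to treat one index, without disturbing the $\delta/8$-discs about the points of $Z\setminus\{a_j,b_j\}$.

Follow the segment from $a_j$ to $b_j$, making a detour around the $\delta/3$-disc about each other point of $Z$ that it approaches. This gives a polygonal path with boundedly many sides, at distance at least $\delta/4$ from those points. Parametrize it smoothly as $p(t)$, stopping at the corners. Let $\chi$ be supported in the $\delta/8$-disc and equal to $1$ on the $\delta/16$-disc. The Hamiltonian
\begin{equation}\label{eq:transl}
\chi(z-p(t))\,\omega_0\big(\dot p(t),z-p(t)\big)
\end{equation}
translates the smaller disc along the path.

It remains to realize an area-preserving germ $\psi$ that fixes $b_j$, which we take as the origin. Join the identity to $D\psi(0)$ by a bounded path in $SL(2,\R)$, and continue with the path $\psi(sz)/s$, $0\le s\le1$. On a disc of definite size, this isotopy is generated by Hamiltonians with bounded derivatives. Cut them off inside the $\delta/8$-disc. Since the isotopy fixes the origin, it is unchanged on a smaller disc of definite size.
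\end{proof}

\subsection{Periodic tubes}
We can now close up any family of orbit segments of bounded density whose ends match to within $O(\rho)$.

\begin{prop}\label{prop:close}
Fix an integer $n\geq1$. For small $\rho$, suppose given finitely many points $z_k\in A$, called stations, at mutual distance at least $\rho/n$. Suppose also given points $x_k\in A$ and a permutation $\pi$ of the indices such that
$$|x_k-z_k|\le2\rho,\qquad |P(x_k)-z_{\pi(k)}|\le2\rho .$$
Then there are a constant $c>0$ and a $\rho$-bounded function $H$, supported in $\Sigma\times([0,1]\cup[3,4])$ within distance $O(\rho)$ of the stations, with the following properties. The discs $\Delta_k$ of radius $c\rho$ about the $z_k$ are disjoint, and:
\begin{itemize}
\item[(i)] The flow of $X_H$ carries $\Delta_k\times\{3\}$ to $\Delta_{\pi(k)}\times\{1\}$ by a translation, and does not meet $(\Sigma_2\cup\bigcup_j\Delta_j)\times[1,3]$ in between.
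\item[(ii)] The orbit from $(z_k,3)$ to $(z_{\pi(k)},1)$ consists of an orbit segment of $X$ that is $O(\rho)$-close to the one from $x_k$ to $P(x_k)$, and of two paths in $\Sigma\times[0,4]$ whose projections to $\Sigma$ have length $O(\rho)$.
\end{itemize}
\end{prop}
\begin{proof}
Let $h_k$ be the holonomy of $X$ along the orbit segment from $x_k$ to $P(x_k)$. It is area-preserving and defined on a disc of definite size, with uniformly bounded derivatives. For $|p-x_k|\le2\rho$, let $s_k(p)$ be the corresponding orbit segment from $(p,4)$ to $(h_k(p),0)$. We call $p$ its departure, $h_k(p)$ its arrival, and its other passages intermediate. The intermediate passages of $s_k(x_k)$ are outside $A$. Hence those of $s_k(p)$ are outside $\Sigma_2$ when $\rho$ is small.

We shall choose points $p_k$ with $|p_k-x_k|\le\rho$. Call a point \emph{marked} if it is a station, or the departure, the arrival or an intermediate passage of some $s_k(p_k)$. We claim that, for a constant $\delta>0$, the choice can be made so that marked points are at mutual distance at least $\delta\rho$, except possibly for the departure and the arrival of the same segment.

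First consider two passages $u,u'$ of one segment, which are not its two ends. Their distance is bounded below independently of $\rho$. Otherwise the subsegments joining them would accumulate on a closed orbit, which has a passage in $\Sigma_0$. Then either both $u$ and $u'$, or a passage between them, would lie in $\Sigma_2$. In both cases an intermediate passage would lie in $\Sigma_2$, which is impossible.

Next, whatever the choices, a disc of radius $\rho$ in $\Sigma$ contains $O(1)$ marked points. Indeed, follow the orbit of its center backwards for time $O(1)$. A segment with a passage in the disc starts within $O(\rho)$ of one of the $O(1)$ passages so obtained. The separation of the stations leaves $O(1)$ possible indices $k$, and each segment has $O(1)$ passages.

Now choose the $p_k$ one at a time. At each step, only $O(1)$ of the stations and previously marked points lie within $O(\rho)$ of $s_k(x_k)$. For each of them, the set of $p$ such that $s_k(p)$ has a passage within $\delta\rho$ of it has area $O(\delta^2\rho^2)$, because holonomies preserve area. For a small constant $\delta\le1/n$, these sets do not cover the $\rho$-disc about $x_k$. This proves the claim.

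Rescale the plane by $1/\rho$ and apply Lemma \ref{lem:move} twice. In both applications we include the intermediate passages in $Z$, so that the Hamiltonian vanishes near them. During $t\in[3,4]$, move $z_k$ to $p_k$ with a translation as germ. During $t\in[0,1]$, move $h_k(p_k)$ to $z_{\pi(k)}$ with germ
$$z\longmapsto h_k^{-1}(z)-p_k+z_{\pi(k)}.$$
The rescaled germs have bounded derivatives, so the resulting $H$ is $\rho$-bounded. For a small constant $c$ and $|w|\le c\rho$, the flow of $X_H$ acts by
$$z_k+w\longmapsto p_k+w\longmapsto h_k(p_k+w)\longmapsto z_{\pi(k)}+w,$$
and the intermediate passages of these orbits avoid $\supp H$ and the discs $\Delta_j$. This gives (i) and (ii).
\end{proof}

\section{Stable hypersurfaces are dense}\label{s:dense}

In this section we prove Theorem \ref{thm:dense}. We first produce a stabilizing form whose differential is supported in finitely many solid tori, and then study the hypersurfaces near the one obtained.

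\subsection{A stabilizing form from signed tubes}

\begin{prop}\label{prop:stab}
For all small $\rho$ there is a $\rho$-bounded function $H$ such that $M_H$ has a stabilizing form $\lambda$ of the following kind. There are finitely many disjoint solid tori $N_j\cong\R/\Z\times D^2$, with coordinates $(\theta,r,\varphi)$, in which $\omega_H=r\,dr\wedge d\varphi$ and $X_H$ is a positive multiple of $\partial_\theta$. The form $d\lambda$ vanishes outside the $N_j$. On $N_j$ it equals $f_j(r)\,\omega_H$, where $f_j$ vanishes near $\partial N_j$.
\end{prop}
\begin{proof}
\emph{Step 1: tubes through all cells.} The image under $P$ of a union of $l$ cells has area $l\rho^2$, so it meets at least $l$ cells. By Hall's marriage theorem there is a permutation $\pi$ of the cells $Q_k\subset A$, and there are points $x_k\in Q_k$, with $P(x_k)\in Q_{\pi(k)}$. Apply Proposition \ref{prop:close} with the centers of the cells as stations. Call the resulting function $H_1$, and put $Y=X_{H_1}$.

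For the rest of the proof we rescale the plane by $1/\rho$. The stations then include all points of $\Z^2\cap\Sigma_2$, and the discs $\Delta_k$ have radius $c$. We may assume $c<1/2$.

Let $e=(c/2,c/2)$. Let $f_0\ge0$ be a radial function of integral $1$, supported in the open disc of radius $c/8$. The two-form $(f_0(z)-f_0(z-e))\,\omega_0$ has integral zero, so it has a primitive $\xi_0$ with compact support in the open disc of radius $c$. Put
$$\xi=\sum_k\xi_0(z-z_k).$$
By Proposition \ref{prop:close}(i), the return map of $Y$ permutes the $\Delta_k$ by translations. So $\xi$ extends to a smooth one-form on $M$, supported in the orbits of these discs, with
$$\xi(Y)=0,\qquad\iota_Yd\xi=0 .$$
On $\Sigma_2\times[1,3]$ the extension is given by the formula above. We shall modify both $Y$ and $\xi$ in this region only.

\emph{Step 2: shifting the positive tubes.} In each component of $\Sigma$, let $J$ be the set of positive integers $j$ with
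$$\Sigma_1\subset[-j+1,j-1]^2,\qquad[-j-1,j+1]^2\subset\Sigma_2 .$$
Then $|J|\ge c_1/\rho$ for a constant $c_1>0$. Let $\tau$ be a non-decreasing smooth function, equal to $0$ near $(-\infty,0]$ and to $1$ near $[1,\infty)$. If a station $z_k$ lies on the boundary of $[-j,j]^2$ with $j\in J$, let $z_k'$ be the next lattice point on this boundary in the counterclockwise direction. For all other stations let $z_k'=z_k$. Define
$$p_k(t)=z_k+\tau(t-1)(z_k'-z_k),\qquad t\in[1,2].$$
These points stay at mutual distance at least $1/\sqrt2$. They lie on the lines of the integer grid, so they stay at distance at least $c/2$ from all the points $z_l+e$.

Let $G$ be the sum of the Hamiltonians \eqref{eq:transl} for the paths $p_k$, where now $\chi$ is supported in the open $c/4$-disc and equals $1$ on the $c/8$-disc. Its flow translates the $c/8$-disc about $z_k$ along $p_k$, and fixes the $c/8$-discs about the points $z_l+e$. In the original scale, $H=H_1+\rho^2G(z/\rho,t)$ is $\rho$-bounded.

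\emph{Step 3: the one-form.} On $\Sigma_2\times[1,2]$ define
$$\lambda_1=\xi-\int_1^t\sum_kf_0(z-p_k(s))\,\iota_{\dot p_k(s)}\omega_0\;ds,
\qquad f=\sum_k\big(f_0(z-p_k(t))-f_0(z-z_k-e)\big).$$
For a constant vector $w$ we have $d(f_0\,\iota_w\omega_0)=(\partial_wf_0)\,\omega_0$. Hence $d_z\lambda_1=f\omega_0$. Moreover $d_zG=\iota_{\dot p_k}\omega_0$ on the support of $f_0(z-p_k(t))$, and $d_zG=0$ on the supports of the negative terms of $f$. So $\partial_t\lambda_1=-f\,d_zG$, and
$$d\lambda_1=f\,(\omega_0+d_zG\wedge dt).$$
Thus $\iota_{X_H}d\lambda_1=0$. In the rescaled coordinates both $\lambda_1$ and $X_H$ are bounded, so $|\lambda_1(X_H)|\le C$ on this region, for a constant $C$.

The paths $p_k$ on the boundary of $[-j,j]^2$ together traverse it once counterclockwise. By the divergence theorem, their contribution to the integral in $\lambda_1$ at $t=2$ is the differential of the convolution $f_0*\mathbf 1_{[-j,j]^2}$. Therefore, near $t=2$,
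$$\lambda_1=\xi-dU,\qquad U=\sum_{j\in J}f_0*\mathbf 1_{[-j,j]^2}.$$
The function $U$ is non-negative, is supported in the interior of $\Sigma_2$, and equals $|J|$ on $\Sigma_1$. On $\Sigma_2\times[2,3]$, where $X_H=\partial_t$, define
$$\lambda_1=\xi-d\big((1-\tau(t-2))\,U\big),\qquad\text{so that}\qquad\lambda_1(X_H)=\tau'(t-2)\,U\ge0 .$$
Outside $\Sigma_2\times[1,3]$ let $\lambda_1=\xi$. We obtain a smooth one-form on $M$ with $\iota_{X_H}d\lambda_1=0$ and $\lambda_1(X_H)\ge-C$ everywhere.

\emph{Step 4: positivity.} By \eqref{eq:holder} and Gronwall's inequality, an orbit segment of $X_H$ of duration $T$ is $O(\rho)$-close to one of $X$. For small $\rho$ it therefore crosses $\Sigma_1\times[2,3]$ vertically. The integral of $\lambda_1$ over the segment is then at least
$$c_1/\rho-CT>0 .$$
Lemma \ref{lem:avg} gives a stabilizing form $\lambda$ with $d\lambda=d\lambda_1$.

Finally, the return map of $X_H$ permutes by translations the $c/8$-discs about the points $z_k$ and $z_k+e$ at level $t=3$. The orbits of these discs form finitely many solid tori with trivial holonomy, and these contain the support of $d\lambda$ in their interior. Since $f_0$ is radial, they have the stated form.
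\end{proof}

\subsection{Nearby hypersurfaces}
We call a closed orbit \emph{elliptic} if its multipliers lie on the unit circle and differ from $\pm1$.

\begin{proof}[Proof of Theorem \ref{thm:dense}]
By \eqref{eq:holder}, we may replace $M$ by a hypersurface given by Proposition \ref{prop:stab}. We write $\omega$ for its two-form and $f=d\lambda/\omega$. The remaining perturbations will be $C^\infty$-small.

\emph{Step 1: irrational rotations.} Choose smaller solid tori $N_j'=\{r\le r_1\}$ that contain $\supp f$ in their interior, and let $N'$ be their union. Let $L$ be the union of the cores. On each $N_j$ put $F(r)=\int_r^\infty f_j(s)s\,ds$, and extend $F$ by zero.

Let $\nu$ be small with $\nu/2\pi$ irrational. Let $h(r)$ be $C^\infty$-small, supported in the interior of the $N_j$, and equal to $-\nu r^2/2$ on $N'$. The form $\omega'=\omega+d(h\,d\theta)$ is induced on a nearby hypersurface $M'$. On $N'$ it equals $r\,dr\wedge(d\varphi-\nu\,d\theta)$, so we may take its characteristic field to be $X'=\partial_\theta+\nu\partial_\varphi$ there. The form $\lambda'=\lambda+\nu F\,d\theta$ satisfies $d\lambda'=f\omega'$, and it stabilizes $M'$ for small $\nu$. The form
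$$\beta=\lambda+F\,d\varphi=\lambda'+F\,(d\varphi-\nu\,d\theta)$$
is closed on $M\setminus L$, and $\beta(X')=\lambda'(X')$ is bounded below by a positive constant.

\emph{Step 2: an open condition.} We claim that $M'$ has a $C^2$-open neighborhood $\mathcal U$ with the following property. For every hypersurface in $\mathcal U$, the continuation of $L$ consists of elliptic orbits, and its complement carries a closed one-form whose value on the characteristic field has positive infimum.

Indeed, the characteristic field $X''$ of a $C^2$-close hypersurface is $C^1$-close to $X'$. The components of $L$ continue to elliptic orbits $\theta\mapsto(\theta,z(\theta))$. The differential equation that they satisfy shows that $z(\theta)$ is $C^2$-small. After conjugating by a diffeomorphism $C^2$-close to the identity, we may assume that $X''$ is tangent to $L$ and is still $\epsilon$-close to $X'$ in the $C^1$-norm, with $\epsilon$ small. The $D^2$-component of $X''-X'$ is then $O(\epsilon r)$, so $d\varphi(X''-X')=O(\epsilon)$. Hence $\beta(X'')=\beta(X')+O(\epsilon)$ on $M\setminus L$, which proves the claim.

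\emph{Step 3: stable hypersurfaces are dense in $\mathcal U$.} Fix a hypersurface in $\mathcal U$ and an integer $l\geq2$. We now write $L$ for the continued link. After a $C^\infty$-small perturbation, the rotation numbers of its components are irrational. By the Birkhoff normal form \cite[Appendix 7]{Ar}, each component has tubular coordinates $(\theta,z)$ in which the two-form is $\omega_0+dg\wedge d\theta$, with
$$g=g_0(|z|^2)+O(|z|^{l+1}).$$
Subtract $\chi(z/\delta)(g-g_0)$ from $g$, where $\chi$ is a cut-off function equal to $1$ near $0$. This perturbation has $C^l$-norm $O(\delta)$, so we remain in $\mathcal U$. We show that the resulting hypersurface is stable.

Let $\beta$ be its closed form from Step 2. On an invariant solid torus $\{r\le\delta_1\}$ about each component of $L$, its characteristic field is $X=\partial_\theta+\nu(r)\partial_\varphi$, for a smooth function $\nu$. On $\{0<r\le\delta_1\}$ write $\beta=a\,d\varphi+b\,d\theta+du$, with $a,b$ constant. Averaging $\beta(X)$ over the invariant tori shows that $a\nu(r)+b$ has a positive lower bound.

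Cut off $u$ radially, so that $\beta=a\,d\varphi+b\,d\theta$ for $r\le\delta_1/2$. This does not change the averages of $\beta(X)$ with respect to ergodic measures on $M\setminus L$. Let $\delta_2<\delta_1/2$, and let $\kappa(r)$ be non-increasing, equal to $1$ near $0$ and to $0$ near $\delta_2$. On $\{r\le\delta_2\}$ replace $\beta$ by
$$\lambda_2=a(1-\kappa(r))\,d\varphi+\Big(b-a\int_r^{\delta_2}\kappa'(s)\nu(s)\,ds\Big)d\theta .$$
This form extends smoothly over $L$, and $d\lambda_2=-a\kappa'\,dr\wedge(d\varphi-\nu\,d\theta)$ has $X$ in its kernel. Furthermore
$$\lambda_2(X)=a\nu(r)+b+a\int_r^{\delta_2}\kappa'(s)\big(\nu(r)-\nu(s)\big)\,ds,$$
which is positive if $\delta_2$ is small. Lemma \ref{lem:avg} applies to the resulting form on $M$. Since $l$ was arbitrary, stable hypersurfaces are $C^\infty$-dense in $\mathcal U$.

\emph{Step 4: non-degeneracy.} Consider the graphs $M'_H$ over $M'$ of small functions $H$ that vanish on $N'$. They lie in $\mathcal U$, and by \eqref{eq:loc} they are stabilized by $\lambda'$. Let $\mathcal O_l$ be the set of such $H$ for which no closed orbit of period at most $l$, simple or multiple, has $1$ as a multiplier. This set is $C^\infty$-open. By Baire's theorem it remains to show that it is dense.

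Given $H$, the irrational tori $\partial N'$ contain no closed orbit. So they have a compact neighborhood $B$ that is avoided by all closed orbits of period at most $l$, for $H$ and for all nearby functions. By Robinson's theorem \cite[Theorem 1]{Ro}, non-degenerate hypersurfaces are $C^\infty$-dense. Hence there is an arbitrarily small $G$ such that $M'_{H+G}$ is non-degenerate. Let $\chi$ vanish on $N'$ and equal $1$ outside $N'\cup B$. A closed orbit of $M'_{H+\chi G}$ of period at most $l$ is either a cover of a core, or lies in the open set $M\setminus(N'\cup B)$, where $H+\chi G=H+G$. In both cases it is non-degenerate, so $H+\chi G\in\mathcal O_l$.
\end{proof}

\section{Instability is locally generic}\label{s:gen}

To finish the proof of Theorem \ref{thm:main}, we replace the measure of Lemma \ref{lem:meas} by an obstruction that survives perturbations. The use of persistent closed orbits with actions of opposite signs to rule out the contact type property is known; see \cite[Theorem 15]{CT}.

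\begin{prop}\label{prop:robust}
Assume $M\notin\CS(W)$. Let $m$ be given by Lemma \ref{lem:meas} and let $K=\supp m$. For all small $\rho$ there is a $\rho$-bounded function $H$, supported within distance $O(\rho)$ of $K$, such that a $C^1$-neighborhood of $M_H$ is disjoint from $\CS(W)$.
\end{prop}
\begin{proof}
\emph{Step 1: closed chains.} On $A\times[0,4]$ the measure $m$ has the form $m_A\times dt$. The measure $m_A$ is non-zero and $P$-invariant, and it is carried by passages of orbits in $K$. Assign measurably to each $x\in A$ a cell containing it, and let $z(x)$ be the center of that cell. Identify $\Sigma$ with $\Sigma\times\{2\}$. Let $c_x$ be the path that goes straight from $z(x)$ to $x$, follows the flow to $P(x)$, and goes straight to $z(P(x))$. By invariance of $m_A$, the straight parts cancel on average. Hence
\begin{equation}\label{eq:mean}
\int_A\Big(\int_{c_x}\lambda\Big)\,dm_A(x)=\int\lambda(X)\,dm=0\qquad\text{for all }\lambda\in\mathcal E .
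\end{equation}

Give the edge from $z$ to $z'$ the weight $m_A\{x: z(x)=z,\ z(P(x))=z'\}$. At each center the incoming and outgoing weights agree, so these weights are a positive combination of simple cycles. For each of these cycles, choose one point $x$ for each edge, distributed according to the normalized restriction of $m_A$ to the set defining that edge. The corresponding paths $c_x$ form a closed curve, which we call a chain.

By \eqref{eq:mean}, the origin of $E^*$ is an average of the functionals given by integration over chains. In finite dimensions an average lies in the convex hull of the values averaged. So Carath\'eodory's theorem gives chains $C_1,\dots,C_q$, with $q\le b_1(M)+2$, and weights $s_j>0$ such that
\begin{equation}\label{eq:zero}
\sum_js_j\int_{C_j}\lambda=0\qquad\text{for all }\lambda\in\mathcal E .
\end{equation}
Each $C_j$ has at most one edge starting in any given cell, and follows orbits in $K$. Let $l_j$ be its number of edges.

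\emph{Step 2: closed orbits.} Take two copies of each chain, labeled $+$ and $-$. Each cell is then used at most $2q$ times. Give each use its own station inside the cell, with all stations at mutual distance at least $\rho/n$, where $n$ depends only on $b_1(M)$. Proposition \ref{prop:close} gives a function $H_1$ and closed orbits $\gamma_j^\pm$ of $X_{H_1}$, homotopic to $C_j$, whose return maps are the identity near the orbits. By \eqref{eq:zero},
\begin{equation}\label{eq:hom}
\sum_js_j[\gamma_j^\pm]=0\quad\text{in }H_1(M;\R).
\end{equation}

If $\omega=d\eta$ is exact, define the action of a closed curve in $M_H$ as the integral of $\eta+H\lambda_0$. By Proposition \ref{prop:close}(ii), a homotopy from $\gamma_j^\pm$ to $C_j$ can be built from two kinds of pieces. The first are strips tangent to $X$, on which $\omega$ vanishes. The second are $l_j$ discs in $\Sigma\times[0,4]$ whose boundaries project to loops of length $O(\rho)$, so that each has $\omega$-area $O(\rho^2)$. Since also $H_1=O(\rho^2)$, the action of $\gamma_j^\pm$ in $M_{H_1}$ is $\int_{C_j}\eta+O(l_j\rho^2)$.

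At each station $z_k$ of $\gamma_j^\pm$, add to $H_1$ the function
$$\tau'(t-1)\,\chi\Big(\frac{z-z_k}{\rho}\Big)\big(\pm R\rho^2+\epsilon\,|z-z_k|^2\big).$$
Here $\tau$ is as in the proof of Proposition \ref{prop:stab}, and $\chi$ is supported in the $c$-disc and equal to $1$ near $0$. The constant $R$ is large, and $\epsilon\in(0,1)$ is chosen so that $2\epsilon l_j\notin2\pi\Z$ for all $j$. The resulting function $H$ is $\rho$-bounded and is supported within $O(\rho)$ of $K$. The curves $\gamma_j^\pm$ are still closed orbits, and their return maps are now non-trivial rotations near the fixed point. In the exact case their actions have changed by $\pm Rl_j\rho^2$. For $R$ large, \eqref{eq:zero} therefore gives
\begin{equation}\label{eq:act}
\sum_js_j\,\mathrm{action}(\gamma_j^-)<0<\sum_js_j\,\mathrm{action}(\gamma_j^+).
\end{equation}

\emph{Step 3: persistence.} If $H'$ is $C^1$-close to $H$, the return maps of $X_{H'}$ are $C^0$-close to those of $X_H$. An isolated fixed point of index one persists under such perturbations. So $X_{H'}$ has closed orbits $C^1$-close to the $\gamma_j^\pm$. We keep the same names for them. They satisfy \eqref{eq:hom} and, in the exact case, \eqref{eq:act}.

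Suppose that $\lambda$ stabilizes $M_{H'}$ and that $d\lambda=a\,\omega_{H'}$ with $a$ constant. Both sums $\sum_js_j\int_{\gamma_j^\pm}\lambda$ are positive. If $a=0$, this contradicts \eqref{eq:hom}. If $a\ne0$, then $\omega$ is exact and $\lambda-a(\eta+H'\lambda_0)$ is closed. By \eqref{eq:hom} and \eqref{eq:act} the two sums then have opposite signs, again a contradiction.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
Since $\CS(W)$ is a $C^1$-open set of stable hypersurfaces, (c) implies (a).

Assume (a), and take $H$ from Proposition \ref{prop:robust}. By \eqref{eq:holder}, $M_H$ is arbitrarily $C^{1,\alpha}$-close to $M$. Let $\mathcal V$ be a $C^1$-open neighborhood of $M_H$, consisting of graphs over $M$ and disjoint from $\CS(W)$. By Proposition \ref{prop:nonint} with empty $K$, the unstable hypersurfaces are residual in $\mathcal V$. By Theorem \ref{thm:dense}, $\mathcal V$ contains stable hypersurfaces $\tilde M$ arbitrarily $C^{1,\alpha}$-close to $M_H$. This proves (c).

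Suppose in addition that $M$ is stable. By Lemma \ref{lem:flat}, fix a stabilizing form $\lambda$ such that $f=d\lambda/\omega$ is locally constant near $\supp m$. For small $\rho$, the function $H$ is $C^1$-small and $f$ is locally constant near its support. By \eqref{eq:loc}, the forms $\lambda+sfH\lambda_0$ stabilize $M_{sH}$ for $0\le s\le1$. This is a stable isotopy, and we can take $\tilde M=M_H$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:intro}]
For (i), intersect the set $\mathcal V$ above with the $C^2$-neighborhood provided by Theorem \ref{thm:dense}. For (ii), apply Theorem \ref{thm:dense} to the zero section of $M\times(-\varepsilon,\varepsilon)$ with the symplectic form $\iota_X\mu+d(s\lambda_0)$. Then define $Y$ by $\iota_Y\mu=\iota_X\mu+d(H\lambda_0)$.
\end{proof}

\section{Density fails in class $C^2$}\label{s:sharp}

We conclude by showing that the exponents in Theorem \ref{thm:dense} cannot be improved. Anosov flows were used as obstructions to stability in \cite{CFP,CG}. The magnetic flow below is a variant of the example of G.~and M.~Paternain \cite{PP}. That every symplectic four-manifold contains Anosov hypersurfaces was observed by Beiner \cite[Proposition 1.10]{Be}.

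\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Let $S$ be the closed non-orientable surface of Euler characteristic $-4$. It has a Lagrangian embedding in $\R^4$ \cite{Gi}, and hence in $W$, by scaling and Darboux's theorem. By Weinstein's neighborhood theorem and fiberwise scaling, it suffices to construct the hypersurface in $T^*S$.

Let $\gamma\subset S$ be a simple closed curve bounding a one-holed torus $S_+$. For every $\ell>0$ there is a hyperbolic metric on $S$ in which $\gamma$ is a geodesic of length $\ell$. The interior of $S_+$ contains an embedded ideal triangle, and therefore an embedded disc of radius $1/2$. Let $b\geq0$ be a non-zero radial bump function in this disc, independent of $\ell$, and let $a=\int_{S_+}b\,dA>0$. Since $H^2(S;\R)=0$, we can write $b\,dA=d\vartheta$ for a one-form $\vartheta$ on $S$. Define
$$M=\{(q,p)\in T^*S:\ |p-\vartheta_q|=1\}.$$
Its characteristic flow is the unit-speed magnetic flow of the field $b\,dA$.

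On a surface of curvature $-1$, such a flow is Anosov as soon as $|b|$ and $|db|$ are smaller than a universal constant \cite{Go,Wo}. We apply this on the orientation cover of $S$. So we first fix $b$ small enough, and then choose $\ell<a$.

Since $b$ vanishes near $\gamma$, the two orientations of $\gamma$ give closed orbits $\gamma^\pm$. The Liouville form evaluates on the flow as $1+\vartheta(\dot q)$. By Stokes' theorem its integrals over $\gamma^\pm$ are $\ell\pm a$, which have opposite signs. Both orbits are zero in $H_1(M;\R)$. Indeed, $\gamma$ bounds in $S$, and the class of the fiber of $M\to S$ equals its own negative because $S$ is non-orientable. As in Step 3 of the proof of Proposition \ref{prop:robust}, it follows that $M$ is neither of contact type nor has a global cross-section.

The Anosov property, the hyperbolic orbits $\gamma^\pm$ and the signs of their actions all persist under $C^2$-perturbations of $M$. An Anosov flow has no non-constant smooth first integral, because the differential of a first integral vanishes on the stable, unstable and flow directions. Hence every hypersurface $C^2$-close to $M$ lies outside $\CS(W)$ and has only constant first integrals. It is therefore unstable.
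\end{proof}

\begin{thebibliography}{CDHR}
\bibitem[Ar]{Ar} V.~I.~Arnold, \emph{Mathematical methods of classical mechanics}, 2nd ed., Springer, 1989.
\bibitem[Be]{Be} G.~Beiner, \emph{Infinite ECH capacities and Anosov flows}, arXiv:2606.28316.
\bibitem[C]{C} R.~Cardona, \emph{Stability is not open or generic in symplectic four-manifolds}, arXiv:2305.13158.
\bibitem[CEP]{CEP} R.~Cardona, O.~Edtmair, R.~Prasad, \emph{KAM splittings and equidistributed periodic orbits for stable hypersurfaces}, arXiv:2609.25465.
\bibitem[CG]{CG} R.~Cardona, F.~Gironella, \emph{Non-density results in high dimensional stable Hamiltonian topology}, arXiv:2407.01357.
\bibitem[CT]{CT} R.~Cardona, F.~Torres de Lizaur, \emph{Contact type solutions and non-mixing of the 3D Euler equations}, arXiv:2312.03514.
\bibitem[CFP]{CFP} K.~Cieliebak, U.~Frauenfelder, G.~P.~Paternain, \emph{Stability is not open}, Ann. Inst. Fourier 60 (2010), 2449--2459.
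\bibitem[CV]{CV} K.~Cieliebak, E.~Volkov, \emph{First steps in stable Hamiltonian topology}, J. Eur. Math. Soc. 17 (2015), 321--404.
\bibitem[CV2]{CV2} K.~Cieliebak, E.~Volkov, \emph{Stable Hamiltonian structures in dimension 3 are supported by open books}, J. Topol. 7 (2014), 727--770.
\bibitem[CDHR]{CDHR} V.~Colin, P.~Dehornoy, U.~Hryniewicz, A.~Rechtman, \emph{Generic properties of 3-dimensional Reeb flows: Birkhoff sections and entropy}, arXiv:2202.01506.
\bibitem[Gi]{Gi} A.~B.~Givental, \emph{Lagrangian imbeddings of surfaces and unfolded Whitney umbrella}, Funct. Anal. Appl. 20 (1986), 197--203.
\bibitem[Go]{Go} N.~Gouda, \emph{Magnetic flows of Anosov type}, Tohoku Math. J. 49 (1997), 165--183.
\bibitem[HZ]{HZ} H.~Hofer, E.~Zehnder, \emph{Symplectic invariants and Hamiltonian dynamics}, Birkh\"auser, 1994.
\bibitem[La]{La} P.~D.~Lax, \emph{Approximation of measure preserving transformations}, Comm. Pure Appl. Math. 24 (1971), 133--135.
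\bibitem[PP]{PP} G.~P.~Paternain, M.~Paternain, \emph{Critical values of autonomous Lagrangian systems}, Comment. Math. Helv. 72 (1997), 481--499.
\bibitem[Ro]{Ro} R.~C.~Robinson, \emph{Generic properties of conservative systems}, Amer. J. Math. 92 (1970), 562--603.
\bibitem[Sc]{Sc} S.~Schwartzman, \emph{Asymptotic cycles}, Ann. of Math. 66 (1957), 270--284.
\bibitem[St]{St} S.~Sternberg, \emph{On differential equations on the torus}, Amer. J. Math. 79 (1957), 397--402.
\bibitem[Su]{Su} D.~Sullivan, \emph{Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. 36 (1976), 225--255.
\bibitem[Wo]{Wo} M.~P.~Wojtkowski, \emph{Magnetic flows and Gaussian thermostats on manifolds of negative curvature}, Fund. Math. 163 (2000), 177--191.
\end{thebibliography}

\end{document}
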